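\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{Thm}{Theorem}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\Inv}{Inv}
\DeclareMathOperator{\Int}{int}

\begin{document}

\title[Periodic points of analytic dissipative maps]
{A double exponential bound for the number of periodic points of analytic dissipative maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Arnold asked whether the number of periodic points of a map can grow faster than any prescribed function of the period. This happens for smooth dissipative diffeomorphisms (Kaloshin) and for real analytic area-preserving ones (Asaoka). We prove that it never happens for real analytic dissipative maps. In any dimension, an isolated invariant set on which an analytic map contracts two-dimensional areas contains at most $\exp(\exp(Cn))$ isolated periodic points of period $n$. No genericity or hyperbolicity is assumed.
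\end{abstract}

\maketitle

\section{Introduction and statement of the main result}

A problem of Arnold \cite[Problem 1989-2]{Ar} is the following: {\it can the number of isolated periodic points of a map exceed any prescribed function of the period, along a subsequence of periods?} Artin and Mazur \cite{AM} proved that the growth is at most exponential for a dense set of maps. By Martens, de Melo and van Strien \cite{MMS}, the same holds for all real analytic maps of an interval. On the other hand, Kaloshin \cite{Ka} proved that arbitrarily fast growth is generic in the Newhouse domains of smooth surface diffeomorphisms, including the dissipative ones; see \cite{AST, Be} for other settings.

Less is known for real analytic maps in dimension greater than one. Kaloshin's construction starts from highly degenerate periodic orbits, and Gonchenko, Turaev and Shilnikov \cite{GTS} showed that maps with such orbits are dense in the analytic Newhouse domains too. Asaoka \cite{As} obtained arbitrarily fast growth for analytic area-preserving diffeomorphisms. Asaoka, Shinohara and Turaev \cite[Introduction]{AST} point out that it is not known what happens in the analytic case without area preservation.

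The known upper estimates concern special maps, such as algebraic ones \cite{AM}, or almost all maps \cite{KH}, or the periodic orbits with Lyapunov exponents bounded away from zero \cite{Bu}. For an individual analytic dissipative map there are finiteness theorems for each period, going back to Nakajima and Seifert \cite{NS}; see also \cite{Sm, OY}. They give no rate of growth.

Here we settle the dissipative case: {\it for every real analytic map that contracts areas on an isolated invariant set, the number of isolated periodic points in this set is at most doubly exponential in the period.} We begin with the definitions.

\subsection{Isolated invariant sets}

Let $M$ be a real analytic manifold, $U\subset M$ an open set, and $f:U\to M$ a real analytic map, not necessarily invertible. For a compact set $V\subset U$, let $\Inv V$ be the union of all two-sided orbits $(x_j)_{j\in\Z}$, $x_{j+1}=f(x_j)$, contained in $V$.

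\begin{Def}
A set $\Lambda$ is an \emph{isolated invariant set} if $\Lambda=\Inv V\subset\Int V$ for some compact $V\subset U$.
\end{Def}

Such a set is compact, and $V$ may be replaced by any smaller compact neighborhood of $\Lambda$. The basic example is an attractor, where $f(V)\subset\Int V$. We denote by $P_n(f,\Lambda)$ the number of isolated points of $\Fix f^n$ that belong to $\Lambda$.

\subsection{Dissipative sets}

The norm of the exterior square $\wedge^2Df$ is the largest factor by which $Df$ multiplies two-dimensional areas. On a surface it equals $|\det Df|$.

\begin{Def}
A compact invariant set $\Lambda$ is \emph{dissipative} if there is $k\ge1$ such that $\|\wedge^2Df^k(x)\|<1$ for all $x\in\Lambda$.
\end{Def}

This property does not depend on the Riemannian metric. In dimensions greater than two it is often called sectional dissipativity. It holds, for instance, for the attractors of the period maps of damped oscillators $\ddot x+c\dot x+g(t,x)=0$, $c>0$, such as the forced pendulum and the forced Duffing equation.

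\subsection{Main result}

\begin{Thm}[Main Theorem]\label{thm:main}
Let $\Lambda$ be a dissipative isolated invariant set of a real analytic map $f$. Then there is $C>0$ such that
\begin{equation}\label{eq:main}
P_n(f,\Lambda)\le\exp(\exp(Cn))\qquad\text{for all } n\ge1 .
\end{equation}
Moreover, there is $q\ge1$ such that the same estimate holds for the number of all points of $(\Lambda\cap\Fix f^n)\setminus\Fix f^q$.
\end{Thm}

Analyticity and strict area contraction are both needed for any bound of this kind. By \cite{Ka}, there is no such bound for $C^\infty$ area-contracting embeddings of a disc. By \cite{As}, there is none for analytic maps with $\|\wedge^2Df\|\equiv1$. We do not claim that the rate in \eqref{eq:main} is optimal. Whether it can be lowered to a single exponential remains open.

\begin{Cor}\label{cor:ball}
Let $D\subset\R^d$, $d\ge2$, be a closed ball. Let $f$ be real analytic near $D$, with $f(D)\subset\Int D$ and $\|\wedge^2Df\|<1$ on $D$. Then, for some $C$ and all $n$, the map $f^n$ has at most $\exp(\exp(Cn))$ fixed points in $D$.
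\end{Cor}

On surfaces, faster growth requires a part of the dynamics that preserves area on average.

\begin{Cor}\label{cor:surf}
Let $f$ be a real analytic diffeomorphism of a closed surface $M$. Then $P_n(f,M)\le\exp(\exp(Cn))$ for some $C$ and all $n$, unless some chain recurrence class of $f$ carries an invariant probability measure $\mu$ with
$\int\log|\det Df|\,d\mu=0$.
\end{Cor}

\subsection{Growth--and--Zeros Theorem}

Fixed points will be counted by the following consequence of Jensen's formula, see \cite{IY, IP}. We use the form given in \cite{IL}, where it is applied to the displacement function of a Poincar\'e map.

\begin{Thm}\label{thm:gz}
Let $\Omega\subset\C$ be a bounded simply connected domain. Let $K\subset\Omega$ be a path connected compact set of intrinsic diameter $\Delta$, at distance at least $\varepsilon$ from $\partial\Omega$. If $g\not\equiv0$ is holomorphic near $\overline\Omega$, then
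$$
\#\{t\in K: g(t)=0\}\le e^{2\Delta/\varepsilon}\,\log\frac{\max_{\overline\Omega}|g|}{\max_K|g|}.
$$
\end{Thm}

The proof of Theorem~\ref{thm:main} has three steps.

-- Area contraction leaves at most one neutral direction for $f^n$. Hence the nearly degenerate fixed points of $f^n$ lie on one analytic curve.

-- We follow this curve as long as the displacement $f^n-\mathrm{id}$ and its derivative along the curve are small. If this stops somewhere, we get the lower estimate required in Theorem~\ref{thm:gz}.

-- Otherwise the curve closes up and produces an invariant circle. Area contraction shows that such circles, for all $n$ together, lie in a finite union of circles.

A reduction to one scalar equation followed by Jensen's formula was used by Ortega \cite{Or} for the forced pendulum. The use of area contraction to exclude closed invariant curves is due to \cite{NS} in the planar analytic setting, and to Smith \cite{Sm} and Li and Muldowney \cite{LM} in higher dimensions.

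\section{Reduction to one map with controlled derivatives}

\subsection{Passing to the Euclidean space}

By Grauert's theorem \cite{Gr}, $M$ may be regarded as a closed analytic submanifold of some $\R^d$, $d\ge2$. The nearest point projection $\pi$ onto $M$ is analytic near $M$. Replace $f$ by $f\circ\pi$, and $V$ by a thin closed normal tube over $V$. All two-sided orbits of the new map lie in $M$, so $\Lambda$ and the periodic points do not change. On $M$, the derivative $D\pi$ is an orthogonal projection, so $\Lambda$ remains dissipative.

From now on $M=\R^d$. Real open balls are denoted by $B(x,r)$.

\subsection{Orbits near the invariant set}

Put
$$
V_n=\{x: x,f(x),\dots,f^n(x)\in V\}.
$$
After shrinking $V$ we have $\|\wedge^2Df^k\|\le\theta^k$ on $V$, for some $k$ and some $\theta<1$. Cutting an orbit into pieces of length $k$, we get
\begin{equation}\label{eq:area}
\|\wedge^2Df^n(x)\|\le C_0\theta^n\qquad\text{for } x\in V_n,\ n\ge1 .
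\end{equation}

Fix an open set $V'$ with $\Lambda\subset V'$ and $\overline{V'}\subset\Int V$.

\begin{Lem}\label{lem:pseudo}
There is $m\ge1$ with the following property. If $x_{-m},\dots,x_m\in V$ and $|f(x_j)-x_{j+1}|\le1/m$ for $-m\le j<m$, then $x_0\in V'$.
\end{Lem}

\begin{proof}
Otherwise take a counterexample for every $m$. A diagonal subsequence converges to a two-sided orbit in $V$ with $x_0\notin V'$. But then $x_0\in\Inv V=\Lambda\subset V'$.
\end{proof}

\subsection{Complex extension of the iterates}

\begin{Def}
Let $L\ge2$, and let $X\subset B(0,L)$ be compact. A real analytic map $F$, with displacement $\Phi=F-\mathrm{id}$, is \emph{$L$-controlled on $X$} if:
\begin{itemize}
\item[(a)] $F$ is holomorphic in the complex $1/L$-neighborhood of $X$, and there $|\Phi|$, $\|DF\|$, $\|D\Phi\|$ and $\|D^2\Phi\|$ are at most $L$;
\item[(b)] $\|\wedge^2DF\|\le1/10$ on $X$;
\item[(c)] if $x\in X$ and $|\Phi(x)|\le1/L$, then $B(x,1/L)\subset X$.
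\end{itemize}
\end{Def}

\begin{Lem}\label{lem:control}
There are $n_0$ and $C_1$ such that $f^n$ is $e^{C_1n}$-controlled on $V_n$ for all $n\ge n_0$.
\end{Lem}

\begin{proof}
Choose $\eta\in(0,1)$ and $A\ge2$ such that $f$ is holomorphic, with $\|Df\|\le A$, in the complex $\eta$-neighborhood of $V$, and such that the real $2\eta$-neighborhood of $V'$ lies in $V$. If $x\in V_n$, $z\in\C^d$ and $|z-x|<\eta A^{-n}$, then by induction
\begin{equation}\label{eq:shadow}
|f^j(z)-f^j(x)|\le A^j|z-x|<\eta,\qquad 0\le j\le n .
\end{equation}
So $f^n$ is holomorphic in the complex $\eta A^{-n}$-neighborhood of $V_n$, and is bounded there uniformly in $n$. The Cauchy estimates give (a) for $L=e^{C_1n}$ with $C_1$ large. We also arrange that $1/L\le\min(1/m,\eta A^{-n}/2)$. For large $n$, property (b) follows from \eqref{eq:area}.

Let $x\in V_n$ and $|f^n(x)-x|\le1/L$. Repeat the sequence $x,\dots,f^{n-1}(x)$ periodically. By Lemma~\ref{lem:pseudo}, all its points lie in $V'$. The point $f^n(x)$ is within $\eta$ of $x\in V'$. Now \eqref{eq:shadow} gives $B(x,1/L)\subset V_n$, which is (c).
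\end{proof}

\subsection{Fixed points outside invariant circles}

By a \emph{circle} we mean the image of an injective Lipschitz map $\R/\Z\to\R^d$. It is \emph{invariant} for $F$ if $F$ maps it onto itself by an orientation preserving homeomorphism.

\begin{Lem}[First Main Lemma]\label{lem:main1}
There is $a=a(d)$ such that, if $F$ is $L$-controlled on $X$, then all but at most $\exp(L^a)$ fixed points of $F$ in $X$ lie on invariant circles contained in $X$.
\end{Lem}

This lemma is proved in the next section, except for one technical statement that is postponed to Section~\ref{sec:circle}.

\section{The estimate of the number of fixed points of a controlled map}

In this section and in Section~\ref{sec:circle}, $F$ is $L$-controlled on $X$. The letter $c$ denotes positive constants that depend only on $d$ and may change from line to line. A quantity is \emph{moderate} if it is at most $L^c$. Since $L\ge2$, any constant depending only on $d$ is moderate. We will often use the fact that an $L^{-c}$-separated subset of $X$ has a moderate number of points.

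\subsection{Contraction across a neutral direction}

\begin{Lem}\label{lem:lin}
Let $x\in X$, and let $e$ be a unit vector with $|D\Phi(x)e|\le1/(10L)$. Let $Q$ be the orthogonal projection onto $e^\perp$. Then $\|Q\,DF(x)\|\le1/5$.
\end{Lem}

\begin{proof}
For a unit vector $w$, properties (a) and (b) give
$$
|Q\,DFw|=|DFw\wedge e|\le|DFw\wedge DFe|+|DFw|\,|D\Phi\, e|\le\tfrac1{10}+\tfrac1{10}.\qedhere
$$
\end{proof}

Put
$$
\sigma(x)=\min_{|e|=1}|D\Phi(x)e|,\qquad
Z_\delta=\{x\in X:|\Phi(x)|\le\delta,\ \sigma(x)\le\delta\},
$$
and $Z=Z_{1/(10L)}$. Let $S=(D\Phi)^{T}D\Phi$. The transpose is taken without conjugation, so $S$ is holomorphic.

Let $x\in Z$, and let $e$ be a unit vector with $|D\Phi(x)e|=\sigma(x)$. By Lemma~\ref{lem:lin}, $|D\Phi(x)w|\ge\frac45|w|$ for $w\perp e$. By the minimax principle, the symmetric matrix $S(x)$ has one eigenvalue $\sigma(x)^2\le1/400$, and all the others are at least $16/25$.

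Let $W$ be the complex neighborhood of $Z$ of radius $r_0=1/(100L^2)$. If $x\in Z$ and $|z-x|<r_0$, then $\|S(z)-S(x)\|\le1/50$. Hence $\|(\zeta-S(z))^{-1}\|\le6$ for $|\zeta|=1/4$. Therefore
$$
Q(z)=I-\frac1{2\pi i}\oint_{|\zeta|=1/4}(\zeta-S(z))^{-1}d\zeta
$$
is a holomorphic family of projections of rank $d-1$ on $W$, with $\|Q\|\le3$. It is real at real points. At $x\in Z$ it is the orthogonal projection onto $e^\perp$. By the Cauchy estimates, its first and second derivatives are moderate in the $r_0/2$-neighborhood of $Z$.

\subsection{Description of the curve $\Gamma$}

Define
$$
\Gamma=\{x\in W\cap\R^d: Q(x)\Phi(x)=0\}.
$$
This set contains all real fixed points of $F$ in $W$.

\begin{Lem}\label{lem:curve}
There are $r\le r_0/4$ and $\delta_1\le1/(10L)$, with $1/r$ and $1/\delta_1$ moderate, such that the following holds. Let $\delta\le\delta_1$, $x\in\Gamma\cap Z_\delta$, and let $e$ be a unit vector with $|D\Phi(x)e|=\sigma(x)$.
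\begin{itemize}
\item[(i)] In the box $\{x+se+y:\ |s|<r,\ y\perp e,\ |y|<r\}$, the set $\Gamma$ is a graph $y=u(s)$ over the whole interval $|s|<r$. The function $u$ is holomorphic in the disc $|s|<r$, and
$$
u(0)=0,\qquad |u'|\le1/10,\qquad |u'(0)|\le L^c\delta .
$$
\item[(ii)] The arclength parametrization of this graph, with origin at $x$, extends to a holomorphic map of the disc $|t|<r/2$ into $W$. The points of $\Gamma\cap B(x,r/8)$ correspond to real $t$ with $|t|<r/4$.
\end{itemize}
\end{Lem}

\begin{proof}
Allow $s$ and $y$ to be complex, with $|s|,|y|\le r$. Put $z=x+se+y$ and
$$
G(s,y)=Q(x)Q(z)\Phi(z)\in e^\perp\otimes\C .
$$
For $r$ small we have $\|Q(z)-Q(x)\|<1$. Then $Q(x)$ is injective on the image of $Q(z)$, so $G$ and $Q\Phi$ have the same zeros. We have $G(0,0)=0$ and
$$
DG(0,0)\xi=Q(x)D\Phi(x)\xi+Q(x)\,(DQ(x)\xi)\,\Phi(x).
$$
The last term is at most $L^c\delta|\xi|$. By Lemma~\ref{lem:lin},
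$$
|\partial_sG(0,0)|\le L^c\delta,\qquad \|\partial_yG(0,0)+I\|\le\tfrac15+L^c\delta .
$$
The second derivatives of $G$ are moderate. So we can choose $r$ and $\delta_1$, with moderate inverses, such that
$$
|\partial_sG|\le\tfrac1{20},\qquad\|\partial_yG+I\|\le\tfrac14\qquad\text{for }|s|,|y|\le r .
$$
For each $s$, the map $y\mapsto y+G(s,y)$ is then a contraction of the ball $|y|\le r$ into itself. Its fixed point $u(s)$ is holomorphic in $s$ and real for real $s$, and $|u'(s)|\le\frac43|\partial_sG(s,u(s))|$. This proves (i).

The arclength is $t(s)=\int_0^s(1+u'\cdot u')^{1/2}ds$, where the dot is the complex bilinear product. We have $|t'(s)-1|\le1/100$ in the disc $|s|<r$. Hence $t$ is univalent, and its image contains the disc $|t|<r/2$. This proves (ii).
\end{proof}

For $\delta\le\delta_1$ put
$$
\Gamma_\delta=\{x\in\Gamma\cap X:\ |\Phi(x)|<\delta,\ \sigma(x)<\delta\}.
$$
By property (c), this set is open in $\Gamma$. By Lemma~\ref{lem:curve}, it is a one-dimensional analytic submanifold of $\R^d$. The boxes centered at a maximal $r$-separated subset of $\Gamma_\delta$ cover $\Gamma_\delta$. In each of them, $\Gamma$ has length at most $3r$. Therefore
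\begin{equation}\label{eq:length}
\operatorname{length}\Gamma_\delta\le L^c .
\end{equation}
Each component of $\Gamma_\delta$ is a closed curve or an open arc of finite length.

\subsection{Proof of the First Main Lemma in the case of a closed curve}

\begin{Lem}\label{lem:closed}
There is $\delta\in(0,\delta_1]$, with $1/\delta$ moderate, such that every fixed point of $F$ on a compact component of $\Gamma_\delta$ lies on an invariant circle contained in $X$.
\end{Lem}

The proof is given in Section~\ref{sec:circle}. We fix this $\delta$. It remains to count the fixed points $p\in X$ with $\sigma(p)\ge\delta$, and those that lie on the arcs of $\Gamma_\delta$.

\subsection{Proof of the First Main Lemma in the nondegenerate case}

Let $\Phi(p)=0$ and $\sigma(p)\ge\delta$. For real $z$ with $0<|z-p|<\delta/L$,
$$
|\Phi(z)|\ge\delta|z-p|-\tfrac L2|z-p|^2>0 .
$$
So these fixed points are $\delta/L$-separated, and their number is moderate.

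\subsection{Proof of the First Main Lemma in the case of an arc}

Let $p$ be a fixed point whose component in $\Gamma_\delta$ is an arc. Let $\gamma:(0,T)\to\Gamma_\delta$ be its arclength parametrization, and $p=\gamma(t_p)$. The local extensions given by Lemma~\ref{lem:curve}(ii) agree on overlaps, by the identity theorem. So $\gamma$ extends to a holomorphic map of the complex $r/2$-neighborhood of $[0,T]$ into $W$. There the vector function
$$
g=(g_1,\dots,g_d)=\Phi\circ\gamma
$$
is holomorphic, and $|g|\le L$.

Let $K$ be the closed $r/4$-neighborhood of $[0,T]$ in $\C$, and let $\Omega$ be its open $r/3$-neighborhood. We estimate $\max_K|g|$ from below.

The endpoint $x=\gamma(T)$ lies in $Z_\delta\subset W$, and hence in $\Gamma$. It does not lie in $\Gamma_\delta$, because the arc is a whole component of this manifold. Therefore $|\Phi(x)|=\delta$ or $\sigma(x)=\delta$. In the first case $|g(T)|=\delta$. In the second case $|g'(T)|\ge\delta$, since $\gamma'(T)$ is a real unit vector. In both cases, using the Cauchy inequality in the disc $|t-T|\le r/4$ if necessary, we find an index $i$ with
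$$
\max_K|g_i|\ge\frac{\delta r}{4\sqrt d}.
$$
The set $K$ is convex, its diameter is $T+r/2$, and its distance from $\partial\Omega$ is $r/12$. By Theorem~\ref{thm:gz} and \eqref{eq:length}, the number of zeros of $g_i$ in $K$ is at most
\begin{equation}\label{eq:zeros}
\exp\Bigl(\frac{24T}{r}+12\Bigr)\log\frac{4\sqrt d\,L}{\delta r}\le\exp(L^c).
\end{equation}

Every fixed point in $B(p,r/8)$ lies on $\Gamma$. By Lemma~\ref{lem:curve}(ii), it has the form $\gamma(t)$ with $t$ real and $|t-t_p|<r/4$. This $t$ is a zero of $g_i$ in $K$, whether or not it belongs to $(0,T)$. So \eqref{eq:zeros} bounds the number of all fixed points in $B(p,r/8)$.

Now take a maximal $r/8$-separated subset of the set of fixed points that lie on arcs. It has a moderate number of points, and the balls of radius $r/8$ around them cover this set. Together with the two previous subsections, this proves Lemma~\ref{lem:main1}.

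\section{Periodic circles and the final estimate}

\subsection{Finiteness of the union of the periodic circles}

A circle $\Sigma\subset\Lambda$ is \emph{periodic} if it is invariant for some iterate of $f$. We choose an orientation on each such circle.

We need the following remark. Integration of $1$-forms along a circle $\Sigma$ is given by the vector measure $\tau\,ds$, where $\tau$ is the unit tangent, defined almost everywhere. The support of this measure is all of $\Sigma$. Hence every ball centered on $\Sigma$ supports a smooth $1$-form with nonzero integral along $\Sigma$.

\begin{Lem}[Second Main Lemma]\label{lem:main2}
There are finitely many periodic circles $\Sigma_1,\dots,\Sigma_b$, possibly none, whose union contains every periodic circle.
\end{Lem}

\begin{proof}
Let $\chi:\R^d\to[0,1]$ be a smooth function supported in $\Int V$ and equal to $1$ on $V'$. For a smooth $1$-form $\omega$ on $\R^d$ put
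$$
\omega_k=\chi_k\,(f^k)^*\omega,\qquad \chi_k=\prod_{j=0}^k\chi\circ f^j .
$$
Extended by zero, $\omega_k$ is a smooth form supported in $V_k$. Since $\chi_k=1$ on $\Lambda$,
\begin{equation}\label{eq:inv}
\int_\Sigma\omega_k=\int_\Sigma\omega\qquad\text{if $\Sigma\subset\Lambda$ is an invariant circle of $f^k$.}
\end{equation}

Let $m$ be as in Lemma~\ref{lem:pseudo}. Choose a finite union of open balls $Y\supset\Lambda$ such that $f^j(Y)\subset V'$ for $0\le j\le m$. Let $k\ge2m$ and $x\in Y\cap V_k$. Then $f^j(x)\in V'$ for all $j\le k-m$: for $j\le m$ by the choice of $Y$, and for $m\le j\le k-m$ by Lemma~\ref{lem:pseudo}. So only the last $m$ factors of $\chi_k$ contribute to $d\chi_k$ at $x$. Thus, at this point,
$$
d\omega_k=\chi_k\,(f^k)^*d\omega+\sum_{j=k-m+1}^{k}\Bigl(\prod_{i\ne j}\chi\circ f^i\Bigr)\,(f^j)^*\bigl(d\chi\wedge(f^{k-j})^*\omega\bigr).
$$
Up to a factor in $[0,1]$, each of these $m+1$ terms is the pullback by some $f^j$, $j>k-m$, of a $2$-form bounded independently of $k$. By \eqref{eq:area},
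\begin{equation}\label{eq:closed}
\sup_Y|d\omega_k|\to0\qquad\text{as }k\to\infty .
\end{equation}

The space $H_1(Y,\R)$ is finite-dimensional, because $Y$ is a finite union of open convex sets. Choose periodic circles $\Sigma_1,\dots,\Sigma_b$ whose classes form a basis of the span of the classes of all periodic circles. If $\Sigma$ is any periodic circle, then
$$
\Sigma-\sum_i\alpha_i\Sigma_i=\partial\mathcal S
$$
for some real $\alpha_i$ and some finite Lipschitz $2$-chain $\mathcal S$ in $Y$. Let $k\to\infty$ through values for which $\Sigma$ and all $\Sigma_i$ are invariant for $f^k$. By \eqref{eq:inv}, the Stokes formula and \eqref{eq:closed},
$$
\int_\Sigma\omega-\sum_i\alpha_i\int_{\Sigma_i}\omega=\int_{\mathcal S}d\omega_k\longrightarrow0 .
$$
The left hand side does not depend on $k$, so it vanishes. In particular, $\int_\Sigma\omega=0$ for every $\omega$ supported outside $\bigcup\Sigma_i$. By the remark above, $\Sigma\subset\bigcup\Sigma_i$.
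\end{proof}

\subsection{The final estimate}

We prove Theorem~\ref{thm:main}. All periodic points of an orientation preserving circle homeomorphism have the same least period. By Lemma~\ref{lem:main2}, there is therefore $q\ge1$ such that every periodic point of $f$ lying on a periodic circle is fixed by $f^q$.

Let $n\ge n_0$. By Lemma~\ref{lem:control}, we can apply Lemma~\ref{lem:main1} with $F=f^n$, $X=V_n$ and $L=e^{C_1n}$. Every point of an invariant circle of $f^n$ in $V_n$ has a two-sided orbit in $V$. So such a circle lies in $\Lambda$ and is periodic. Since $\Lambda\subset V_n$, we obtain
\begin{equation}\label{eq:final}
\#\bigl((\Lambda\cap\Fix f^n)\setminus\Fix f^q\bigr)\le\exp(\exp(aC_1n)).
\end{equation}
For $n<n_0$ we use $\Fix f^n\subset\Fix f^{nn_0}$. This proves the second statement of the theorem.

A point of $\Fix f^q$ that is isolated in $\Fix f^n$ is an isolated point of $\Fix f^l$, where $l=\gcd(n,q)$. Hence $P_n(f,\Lambda)$ exceeds the left hand side of \eqref{eq:final} by at most $\sum_{l\mid q}P_l(f,\Lambda)$. This sum does not depend on $n$. It is finite, because $\Lambda$ is compact and a real analytic set has locally finitely many components \cite{BM}. Increasing $C$, we get \eqref{eq:main}.

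\subsection{Proof of the corollaries}

In Corollary~\ref{cor:ball}, the set $\Lambda=\Inv D$ is isolated and dissipative, and contains all periodic points in $D$. A periodic circle $\Sigma$ would bound a cone $\mathcal S\subset D$. For every $1$-form $\omega$ and suitable $k\to\infty$ we would get
$$
\int_\Sigma\omega=\int_{\mathcal S}(f^k)^*d\omega\longrightarrow0,
$$
which is impossible. So there are no periodic circles, and Lemmas~\ref{lem:control} and~\ref{lem:main1} bound the number of all fixed points of $f^n$.

To prove Corollary~\ref{cor:surf}, suppose that no chain recurrence class carries a measure with zero integral. Let $E$ be a class. The invariant probability measures on $E$ form a convex set, so all the integrals $\int\log|\det Df|\,d\mu$ have one sign. Suppose that they are negative; otherwise argue with $f^{-1}$. Then $|\det Df^k|<1$ on $E$ for some $k$. Indeed, if there were $x_k\in E$ with $|\det Df^k(x_k)|\ge1$ for all $k$, then a limit of the measures $\frac1k\sum_{j<k}\delta_{f^j(x_k)}$ would be invariant, with a nonnegative integral.

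We use the following facts from Conley's theory \cite{Co}. Consider the sets $\mathcal A\cap\mathcal R$, where $\mathcal A$ is an attractor and $\mathcal R$ is a repeller, both containing $E$. This family is closed under finite intersections, and its intersection is $E$. Each of its members is an isolated invariant set that meets the chain recurrent set in a relatively open subset.

Hence one of these sets is so close to $E$ that it is dissipative. By compactness, the chain recurrent set is covered by finitely many isolated invariant sets, each dissipative for $f$ or for $f^{-1}$. They contain all periodic points, and Theorem~\ref{thm:main} applies to each of them.

\section{Invariant circles near closed curves of almost fixed points}\label{sec:circle}

It remains to prove Lemma~\ref{lem:closed}. The argument is the usual one for normally attracting manifolds, see \cite{HPS}. We give it in full because we need moderate constants.

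\subsection{Tubular coordinates}

Let $\delta\le\delta_1$, and let $\gamma:\R/T\Z\to\R^d$ be the arclength parametrization of a compact component $\Gamma'$ of $\Gamma_\delta$. The constants $\kappa$, $\rho_0$, $R$ and $\rho$ below depend only on $L$ and $d$. The value of $\delta$ is chosen after them.

In the box of Lemma~\ref{lem:curve} centered at a point of $\Gamma'$, the set $\Gamma'$ is open and closed in the graph. So it is the whole graph. It follows that $T\ge2r$, and that two points of $\Gamma'$ at distance less than $r$ are joined in $\Gamma'$ by an arc at most twice as long as this distance. By the Cauchy estimates, the first three derivatives of $\gamma$ are bounded by a moderate number $\kappa$.

Choose a $T$-periodic family of isometries $N(t):\R^{d-1}\to\gamma'(t)^\perp$ with moderate first and second derivatives. To do this, take a parallel normal frame. Its holonomy lies in $SO(d-1)$, so it equals $e^J$ with $J$ skew-symmetric and $\|J\|\le\pi$. Multiplying the frame by $e^{-tJ/T}$ makes it periodic. Put
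$$
\Psi(t,y)=\gamma(t)+N(t)y,\qquad t\in\R/T\Z,\quad|y|\le\rho_0 .
$$
Here $\rho_0<\min(r/2,1/L,1/(4\kappa))$ has a moderate inverse, and is so small that $D\Psi(t,y)$ is within $1/2$ of the orthogonal matrix $D\Psi(t,0)$.

The map $\Psi$ is injective. Indeed, suppose that $\gamma(t)+\nu=\gamma(t')+\nu'$ for normal vectors $\nu,\nu'$ of length at most $\rho_0$. The chord $\xi=\gamma(t)-\gamma(t')$ is shorter than $r$, so it subtends an arc of length $h\le2|\xi|$. By Taylor's formula,
$$
|\xi|^2=\langle\xi,\nu'-\nu\rangle\le\kappa h^2\rho_0\le4\kappa\rho_0|\xi|^2 .
$$
Hence $\xi=0$. Thus $\Psi$ is a diffeomorphism onto the closed $\rho_0$-neighborhood of $\Gamma'$. This neighborhood lies in $X$, by property (c). The first and second derivatives of $\Psi$ and $\Psi^{-1}$ are moderate.

\subsection{The map in the tubular coordinates}

Let $\delta\le\rho_0/2$. Then
$$
H=(H_1,H_2)=\Psi^{-1}\circ F\circ\Psi
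$$
is defined for $|y|\le\rho_0/(2L)$, and its first and second derivatives are moderate. Since $|\Phi|<\delta$ on $\Gamma'$, the point $H(t,0)$ is within $L^c\delta$ of $(t,0)$. For the same reason, $DH(t,0)$ is within $L^c\delta$ of
$$
D\Psi(t,0)^{-1}\,DF(\gamma(t))\,D\Psi(t,0).
$$
The estimate of $u'(0)$ in Lemma~\ref{lem:curve} gives $|D\Phi(\gamma(t))\gamma'(t)|\le L^c\delta$. We take $\delta$ so small that this is at most $1/(10L)$, and apply Lemma~\ref{lem:lin} with $e=\gamma'(t)$. We conclude that there is a moderate $R\ge1$ such that $\|DH\|,\|D^2H\|\le R$ and
$$
|H(t,0)-(t,0)|\le R\delta,\quad
|\partial_tH(t,0)-(1,0)|\le R\delta,\quad
\|\partial_yH_2(t,0)\|\le\tfrac15+R\delta .
$$

Put $\rho=\min\bigl(\rho_0/(2L),1/(200R^2)\bigr)$, and require finally that $\delta\le\rho/(2R)$. All the conditions on $\delta$ can be met with $1/\delta$ moderate. For $|y|\le\rho$ we get
\begin{equation}\label{eq:H}
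|\partial_tH-(1,0)|\le\frac1{100R},\qquad\|\partial_yH_1\|\le R,\qquad\|\partial_yH_2\|\le\frac13,
\end{equation}
and $|H_2|\le R\delta+\rho/3<\rho$. So $H$ maps the tube $|y|\le\rho$ into itself.

Lift $H$ to the convex set $\mathcal N=\R\times\{|y|\le\rho\}$ in such a way that $|H_1(t,0)-t|\le R\delta<T/2$. The lift, again denoted by $H$, commutes with the translation by $T$. In particular, it has bounded displacement.

\subsection{Proof of Lemma~\ref{lem:closed}}

Consider two points of $\mathcal N$ with difference $(h,w)$, and let $(h',w')$ be the difference of their images. Put $v=10R|w|$ and $v'=10R|w'|$. By \eqref{eq:H},
\begin{equation}\label{eq:diff}
|h'-h|\le\frac{|h|+v}{10},\qquad v'\le\frac{|h|}{10}+\frac v3 .
\end{equation}
Consequently
\begin{equation}\label{eq:cone}
v'-\frac{|h'|}2\le\frac{23}{60}\,v-\frac7{20}\,|h|\le\frac12\Bigl(v-\frac{|h|}2\Bigr).
\end{equation}

Let $\widetilde\Sigma=\bigcap_{k\ge0}H^k(\mathcal N)$. For any two points of $\mathcal N$ we have $v\le20R\rho$. By \eqref{eq:cone}, any two points of $\widetilde\Sigma$ satisfy $v-|h|/2\le2^{-k}\cdot20R\rho$ for every $k$. Hence $v\le|h|/2$ on $\widetilde\Sigma$.

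The map $H^k$ has bounded displacement. So $H^k(\mathcal N)$ is closed and projects onto $\R$. For each $t$, the slices of the sets $H^k(\mathcal N)$ over $t$ are therefore nested nonempty compact sets. Thus $\widetilde\Sigma$ is the graph of a $T$-periodic Lipschitz function on $\R$.

Clearly $H(\widetilde\Sigma)\subset\widetilde\Sigma$. On $\widetilde\Sigma$, the first inequality in \eqref{eq:diff} gives $|h'-h|\le\frac3{20}|h|$. So in the coordinate $t$ the restriction of $H$ to $\widetilde\Sigma$ is an increasing homeomorphism of $\R$. Hence $\Sigma=\Psi(\widetilde\Sigma)\subset X$ is an invariant circle of $F$.

If $p=\gamma(t_p)$ is a fixed point of $F$, then $(t_p,0)$ is a fixed point of $H$, so it belongs to $\widetilde\Sigma$. Thus $p\in\Sigma$. This proves Lemma~\ref{lem:closed} and completes the proof of Theorem~\ref{thm:main}.

\end{document}
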